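\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Ver}{\mathsf{V}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{On the conjectures of Lang and Vojta for curves with a uniform pluricanonical exceptional set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lang's conjecture, rational curves, surfaces of general type, Witt jets.}

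\begin{abstract}
We prove that the rational and elliptic curves on any minimal complex surface of general type have total canonical degree at most an absolute constant times $K^2$. This order of growth is optimal, and no condition on the Chern numbers is needed. More precisely, on such a surface, and on any canonically polarized manifold, there is a divisor in $|mK|$ outside of which all curves satisfy $K\cdot C\leq A(2g-2)$, where $m$ and $A$ depend only on the dimension. The proof uses Witt jets in pluricanonical coordinates.
\end{abstract}

\maketitle

\section{Introduction}

Lang \cite{Lan86} conjectured that the rational and elliptic curves on a variety of general type lie in a proper Zariski-closed subset. Vojta's conjectures \cite{Voj87} suggest a stronger statement: away from an \emph{exceptional set}, the canonical degree of a curve $C$ should be bounded linearly in terms of its geometric genus $g(C)$. The quantitative form of the problem asks how large the exceptional set can be. For a minimal surface $X$, one wants to bound the number and the degrees of the rational and elliptic curves in terms of $K_X^2$.

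Bogomolov \cite{Bog77} proved finiteness when $c_1^2>c_2$, and under the same hypothesis Miyaoka \cite{Miy08} gave explicit bounds in terms of the Chern numbers. Lu and Miyaoka \cite{LM95} obtained bounds on arbitrary surfaces of general type for curves with restricted singularities. Xie and Zhao \cite{XZ26} bounded the degrees in families of surfaces carrying suitable jet differentials. Very recently, work of OpenAI \cite{OAI26} on Vojta's conjecture, using Witt jets, has given finiteness for every surface of general type, and degree bounds that are uniform over a dense open subset of the base of an algebraic family; see the account of Guo, Hou and Xie \cite{GHX26}. Those bounds depend on the family. To our knowledge, their growth with $K_X^2$ has not been determined.

Here we determine it. We show that one multiple of the canonical class, fixed once and for all in each dimension, contains an exceptional divisor.

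\begin{theorem}[Main Theorem]\label{main}
For every $n\geq 2$ there are positive integers $m$ and $A$, depending only on $n$, with the following property. Let $X/\mathbb{C}$ be a smooth projective variety of dimension $n$. Suppose that $K_X$ is ample, or that $X$ is a minimal surface of general type. Then there is a divisor $Z\in|mK_X|$ such that every curve $C\subseteq X$ not contained in $Z$ satisfies
\begin{equation}\label{ineq}
K_X\cdot C\leq A\,(2g(C)-2).
\end{equation}
In particular, $Z$ contains all the rational and elliptic curves of $X$.
\end{theorem}

The constants can be computed from the proof, but they are very large. In the rest of this introduction, $m$ and $A$ are the absolute constants for $n=2$. Intersecting $Z$ with $K_X$ solves the quantitative problem for surfaces:

\begin{theorem}\label{surf}
Let $X/\mathbb{C}$ be a minimal surface of general type. Then
$$\sum_{g(C)\leq 1}K_X\cdot C\leq mK_X^2,$$
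and $X$ contains at most $(m+49)K_X^2$ rational and elliptic curves. Neither bound can be replaced by a function which is $o(K_X^2)$. Moreover, every curve $C\subseteq X$ satisfies
$$K_X\cdot C\leq\max\{A(2g(C)-2),\,mK_X^2\}.$$
\end{theorem}

A classical model for these results is the theorem of Salmon and Clebsch that the lines on a smooth surface of degree $d\geq3$ in $\mathbb{P}^3$ lie on a second surface, of degree $11d-24$; see \cite{BR23} for the history and for refinements. Theorem \ref{main} gives an analogue for curves of arbitrary degree:

\begin{corollary}\label{P3}
Let $X\subseteq\mathbb{P}^3_{\mathbb{C}}$ be a smooth surface of degree $d\geq5$. There is a surface of degree $m(d-4)$, not containing $X$, which contains every curve $C\subseteq X$ with
$$g(C)\leq 1+\frac{(d-4)^2}{2A^2}.$$
In particular, the degrees of these curves add up to at most $md(d-4)$.
\end{corollary}

Both the genus and the total degree have the best possible order in $d$. For all sufficiently large $d$, this proves the following conjecture, recorded in \cite{CFZ17}, with a function $\varphi$ of quadratic growth.

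\begin{conjecture}
There is a strictly increasing integer-valued function $\varphi$ such that a smooth surface of degree $d\geq5$ in $\mathbb{P}^3$ contains only finitely many curves of geometric genus at most $\varphi(d)$.
\end{conjecture}

The proof has three steps, all carried out modulo a large prime $p$. We construct a function on a space of Witt jets of $X$, we show that it vanishes to high order along the jets of each curve violating \eqref{ineq}, and we eliminate the jet variables one level at a time. Every pole is measured against one pluricanonical divisor, and $K_X^n$ cancels from the dimension count. This is why the constants do not depend on $X$.

The idea of applying Witt jets to this problem is due to \cite{OAI26}. We know that work only through the description in \cite{GHX26}, and some of our lemmas may have counterparts in it. We use none of its results; our contribution is the uniformity in Theorem \ref{main} and its consequences. The jet spaces themselves go back to Greenberg \cite{Gre61}, and their use in Diophantine geometry to Buium \cite{Bui96}. Our dimension count adapts those of Green--Griffiths \cite{GG80}, Demailly \cite{Dem11} and Cadorel \cite{Cad19}. Differentiating a jet differential at the cost of poles is an idea of Siu \cite{Siu04}, and the elimination is modelled on Roth's lemma \cite{Rot55}.

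The paper is organized as follows. Section \ref{s2} introduces Witt jets and pluricanonical coordinates. In Section \ref{s3} we construct the auxiliary function and study its translates. Section \ref{s4} contains the zero estimate. We prove Theorems \ref{main} and \ref{surf} in Section \ref{s5}, and Corollary \ref{P3} in Section \ref{s6}.


\section{Definitions and preliminaries}\label{s2}

A \emph{curve} is an integral projective scheme of dimension one. For a prime $p$ we write $k=\overline{\mathbb{F}}_p$ and $W=W(k)$. A $W$-scheme is denoted by a calligraphic letter, and its special fibre by the corresponding plain letter.

\subsection{Witt jets}

For a $k$-algebra $S$, let $W_{r+1}(S)$ be the $W$-algebra of Witt vectors $(a_0,\ldots,a_r)=\sum_i\Ver^i[a_i]$, where $\Ver$ is the Verschiebung and $[\,\cdot\,]$ the Teichm\"uller lift. We will use the following standard facts (see \cite{Ser79}, II.6). The $i$-th component of a sum or difference is a polynomial in the components of the two terms, homogeneous of degree $p^i$ when the $j$-th components have degree $p^j$. Products are given by
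\begin{equation}\label{prod}
\Ver^i[a]\cdot\Ver^j[b]=\Ver^{i+j}[a^{p^j}b^{p^i}].
\end{equation}
In particular, the $(r+1)$-st power of the kernel of $W_{r+1}(S)\to S$ is zero.

Let $\cV$ be an affine $W$-scheme with \'etale coordinates $u=(u_1,\ldots,u_n)\colon\cV\to\mathbb{A}^n_W$. For $f\in\cO(\cV)$, the divided derivatives $f_\beta=\partial^\beta f/\beta!$ lie in $\cO(\cV)$. Given a homomorphism of $W$-algebras $\rho\colon\cO(\cV)\to\Lambda$ and nilpotent elements $\eta_1,\ldots,\eta_n\in\Lambda$, the formula
\begin{equation}\label{taylor}
\rho_\eta(f)=\sum_\beta\rho(f_\beta)\eta^\beta
\end{equation}
defines the unique homomorphism which is congruent to $\rho$ modulo a nilpotent ideal and satisfies $\rho_\eta(u)=\rho(u)+\eta$.

\begin{definition}
Let $\cX$ be a smooth $W$-scheme. Its space of \emph{Witt jets of order $r$} is the $k$-scheme $J_r\cX$ with $J_r\cX(S)=\cX(W_{r+1}(S))$.
\end{definition}

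We have $J_0\cX=X$. For $\cV$ as above, the universal jet is a homomorphism
$$\rho\colon\cO(\cV)\to W_{r+1}(\cO(J_r\cV)),\qquad f\mapsto(f^{(0)},\ldots,f^{(r)}),$$
where $f^{(0)}=\bar f$ is the reduction of $f$. Since $u$ is \'etale, $\cO(J_r\cV)$ is the polynomial ring over $\cO(V)$ in the variables $u_j^{(i)}$ with $1\leq i\leq r$ and $1\leq j\leq n$. We give $u_j^{(i)}$ the \emph{weight} $ip^i$, and the elements of $\cO(V)$ weight zero. The weight of a polynomial is the largest weight of its monomials.

For a polynomial ring $S$ with weighted variables, let $W^\dagger(S)\subseteq W_{r+1}(S)$ be the set of vectors whose $i$-th component has weight at most $ip^i$ for all $i$.

\begin{lemma}\label{dagger}
The set $W^\dagger(S)$ is a $W$-subalgebra, in which each $w$ divides $[w_0]^{r+1}$. The universal jet $\rho$ takes values in $W^\dagger(\cO(J_r\cV))$.
\end{lemma}

\begin{proof}
Homogeneity gives stability under sums and differences, and then \eqref{prod} gives stability under products. The divisibility follows from $([w_0]-w)^{r+1}=0$. Finally, $W^\dagger(\cO(J_r\cV))$ is a nilpotent thickening of $\cO(V)$ containing the $\rho(u_j)$, so $\rho$ factors through it because $u$ is \'etale.
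\end{proof}

Thus $f^{(i)}$ has weight at most $ip^i$ for every $f$. It follows that the weight does not depend on the coordinates, and does not increase under pull-back by a morphism of smooth $W$-schemes.

\begin{definition}
The sheaf $\cE_{r,M}=\cE_{r,M}^{\cX}$ of \emph{Witt jet differentials} is the locally free sheaf on $X$ of functions on $J_r\cX$ of weight at most $M$.
\end{definition}

\begin{lemma}\label{filt}
Let $F$ be the absolute Frobenius of $X$. The sheaf $\cE_{r,M}$ has a filtration by subbundles whose quotients are
$$\bigotimes_{i=1}^r\operatorname{Sym}^{l_i}(F^{i*}\Omega^1_X),\qquad \sum_{i=1}^r ip^il_i\leq M.$$
\end{lemma}

\begin{proof}
Let $i\geq 1$. Apply \eqref{taylor} in $W_{i+1}$ to the jet with coordinates $(u^{(0)},\ldots,u^{(i-1)},0)$ and to $\eta=\Ver^i[u^{(i)}]$. By \eqref{prod},
$$f^{(i)}=\sum_j\bigl(\partial\bar f/\partial u_j\bigr)^{p^i}u_j^{(i)}+\bigl(\text{a function on }J_{i-1}\cV\bigr).$$
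Let $l_i$ be the degree of a monomial in $u^{(i)}_1,\ldots,u_n^{(i)}$, and order the monomials lexicographically by $(l_r,\ldots,l_1)$. The formula shows that the resulting filtration is preserved by changes of coordinates and has the stated quotients.
\end{proof}

\subsection{Pluricanonical coordinates}\label{coord}

Let $X/\mathbb{C}$ be as in Theorem \ref{main}, and write $K=K_X$. If $n=2$, let $m_0=5$, so that $|m_0K|$ is base point free by \cite{Bom73}. If $n\geq3$, let $m_0$ be an integer depending only on $n$ such that $m_0K$ is very ample; it exists by \cite{Dem93}. Put $H=m_0K$.

Choose $s_0,\ldots,s_n\in H^0(X,H)$ without common zeros. They define a generically finite morphism $X\to\mathbb{P}^n$, with ramification divisor $\mathrm{Ram}\sim K+(n+1)H$. Set
$$\Delta=\mathrm{Ram}+\dv(s_0)\in|m_1K|,\qquad m_1=(n+2)m_0+1,\qquad U=X\setminus\Delta.$$
The functions $x_j=s_j/s_0$ are \'etale coordinates on $U$. A curve with $K\cdot C=0$ is contracted in $\mathbb{P}^n$, so it lies in $\Delta$. Each $x_j$ has poles bounded by $\Delta$. The same holds for the vector field $\partial_j=\partial/\partial x_j$, since it comes from a regular vector field on $\mathbb{P}^n$. The form $dx=dx_1\wedge\cdots\wedge dx_n$ satisfies
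\begin{equation}\label{dx}
-(n+1)\Delta\leq\dv(dx)\leq\Delta.
\end{equation}

Consider the sections $\omega_j=s_0^2\,dx_j$ of $\Omega^1_X(2H)$. Take a birational morphism $\pi\colon Y\to X$, with $Y$ smooth and projective, such that for each $j$ the zero scheme of $\omega_1\wedge\cdots\wedge\omega_j$ pulls back to a divisor $E_j$. Then $0=E_0\leq E_1\leq\cdots\leq E_n$. The sections $\omega_1,\ldots,\omega_j$ generically span a subbundle $\mathcal{F}_j\subseteq\pi^*(\Omega^1_X(2H))$ with determinant $\cO(E_j)$. We also write $K$ and $H$ for their pull-backs to $Y$. Thus $\pi^*\Omega_X^1$ has a flag of subbundles with quotients $\cO(L_j)$, where
\begin{equation}\label{flag}
L_j=E_j-E_{j-1}-2H,\qquad L_1+\cdots+L_n\sim K.
\end{equation}
If $n\geq3$ then $\Omega^1_X(2H)$ is globally generated. Hence so are the divisors $N_j=K+2nH-E_j$, which are the determinants of the quotients by the $\mathcal{F}_j$.

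These data, together with any finite number of morphisms from smooth curves to $X$, are defined over a finitely generated ring $R\subseteq\mathbb{C}$. After localizing, $R$ is smooth over $\mathbb{Z}$ and all the properties above hold on every fibre, with the same intersection numbers. There are homomorphisms $R\to k$ for arbitrarily large $p$, and they lift to $R\to W$ by smoothness. We call the base change to $W$ a \emph{model}.

\begin{notation}
From here to the end of Section \ref{s4} we fix a model $\cX\supseteq\cU$. The letters $X,U,Y,\Delta$ refer to the special fibre, and divided derivatives are taken with respect to $x$. A \emph{chart} is an affine open set $\cV\subseteq\cX$ which meets $X$, admits \'etale coordinates, and on which the model of $\Delta$ has an equation $\delta$.
\end{notation}

\begin{lemma}\label{poles}
If $\cV$ is a chart, $f\in\cO(\cV)$ and $\beta\neq0$, then $\delta^{2|\beta|-1}f_\beta\in\cO(\cV)$.
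\end{lemma}

\begin{proof}
The vector fields $\delta\partial_j$ are regular, so $\delta^{2|\beta|-1}\partial^\beta f$ is regular by induction on $|\beta|$. Therefore $\delta^{2|\beta|-1}f_\beta$ is regular where $p\neq0$. It is also regular where $\delta\neq0$. The remaining set has codimension at least two in the normal scheme $\cV$.
\end{proof}


\section{Properties of Witt jet differentials}\label{s3}

\subsection{Global sections}

Write $\chi_1=h^0-h^1$. For an exact sequence $0\to\mathcal{G}'\to\mathcal{G}\to\mathcal{G}''\to0$ of coherent sheaves on a projective variety, the long exact sequence gives
\begin{equation}\label{chi}
\chi_1(\mathcal{G})\geq\chi_1(\mathcal{G}')+\chi_1(\mathcal{G}''),\qquad
\chi_1(\mathcal{G}')\geq\chi_1(\mathcal{G})-h^0(\mathcal{G}'').
\end{equation}

\begin{lemma}\label{morse}
There is a constant $c$, depending only on $n$, with the following property. For integers $a\geq0$ and $b_1,\ldots,b_n$, put $G=aK+\sum_jb_jL_j$ and $b=\sum_j|b_j|$. Then
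$$\chi_1(Y,G)\geq\frac{K^n}{n!}\bigl(a^n-c\,b\,(a+b)^{n-1}\bigr)-O\bigl((a+b+1)^{n-1}\bigr),$$
where the implied constant may depend on the model.
\end{lemma}

\begin{proof}
Suppose first that $n=2$. By \eqref{flag}, both $10K+L_j$ and $11K-L_j$ are linearly equivalent to effective divisors. Since $K$ is nef, $|K\cdot L_j|\leq11K^2$. We have $L_1\cdot L_2=c_2(X)$ and $L_j^2=K\cdot L_j-c_2(X)$. For the complex surface, Noether's formula and inequality give
\begin{equation}\label{noether}
0<c_2\leq 5K^2+36\leq41K^2;
\end{equation}
see \cite{BHPV04}, Chapter VII. Hence $|L_i\cdot L_j|\leq52K^2$ for all $i,j$, and by Riemann--Roch
$$\chi(Y,G)\geq\tfrac12K^2(a^2-22ab-52b^2)-O(a+b+1).$$
There is an integer $\ell\leq 11b$ such that $\ell K+G$ is linearly equivalent to an effective divisor. By Serre duality,
$$h^2(Y,G)\leq h^0(Y,K_Y+\ell K)=h^0(X,(\ell+1)K)\leq\tfrac{121}{2}b^2K^2+O(b+1).$$
As $\chi_1=\chi-h^2$, we can take $c=173$.

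Now let $n\geq3$. The divisor $B_0=N_0+\cdots+N_{n}+2H$ is nef. So are $B_0-K$ and $B_0\pm L_j$, because $L_j=N_{j-1}-N_j-2H$. With $\lambda=(n+1)(2nm_0+1)+2m_0$, the divisor $\lambda K-B_0$ is effective, so $B_0^n\leq\lambda^nK^n$. Adding a small ample class to $B_0$, we get an ample $\mathbb{Q}$-divisor $B$ with $B^n\leq2\lambda^nK^n$. Fix a smooth very ample divisor $T\sim\ell B$, for some integer $\ell\geq 1$.

Put $b'=\lceil b/\ell\rceil$ and $G'=G+b'T$. The divisors $G'-aK$ and $(a+2b+\ell)B-G'$ are nef. Hence $G'$ is nef, and
$$G'^n\geq a^nK^n,\qquad G'^{n-1}\cdot T\leq\ell(a+2b+\ell)^{n-1}B^n.$$
On a fixed smooth projective variety of dimension $e$, a nef divisor $D$ of degree $O(t)$ has $h^0(D)=D^e/e!+O(t^{e-1})$ and $h^i(D)=O(t^{e-1})$ for $i>0$. This follows by induction on $e$ from Fujita's vanishing theorem, which holds in every characteristic \cite{Fuj83}. Applying \eqref{chi} $b'$ times, and using $h^0(T,G'-iT)\leq h^0(T,G')$ for $i\geq0$, we obtain
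\begin{align*}
\chi_1(Y,G)&\geq\chi_1(Y,G')-b'h^0(T,G')\\
&\geq\frac{1}{n!}\bigl(a^nK^n-nb(a+2b)^{n-1}B^n\bigr)-O\bigl((a+b+1)^{n-1}\bigr).
\end{align*}
We can take $c=2^nn\lambda^n$.
\end{proof}

\begin{proposition}\label{exist}
There are an integer $r\geq1$ and a number $\tau>0$, depending only on $n$, such that for every model there are integers $M\geq1$ and $e\geq\tau M$ with
$$H^0(X,\cE_{r,M}(-e\Delta))\neq0.$$
\end{proposition}

\begin{proof}
Let $(y_{ij})$, with $1\leq i\leq r$ and $1\leq j\leq n$, be uniformly distributed in the simplex $\{y_{ij}\geq0,\ \sum y_{ij}\leq1\}$. Each $y_{ij}$ has mean $(nr+1)^{-1}$ and $q$-th moment at most $q!\,(nr+1)^{-q}$, and distinct coordinates are negatively correlated. Put
$$\xi_j=\sum_{i=1}^r\frac{y_{ij}}{i},\qquad \theta=\sum_{i=1}^r\frac1i,\qquad\mu=\frac{\theta}{nr+1},\qquad\gamma=2\sum_{j=1}^n\Bigl|\frac{\xi_j}{\mu}-1\Bigr|.$$
Then $\xi_j/\mu$ has mean $1$ and variance at most $2/\theta^2$. By Minkowski's inequality its $L^{2n}$ norm is at most $2n$. By H\"older's inequality, the $L^n$ norm of $\gamma$ tends to zero as $r\to\infty$. Fix $r$, depending only on $n$, such that the expectation of $c\gamma(1+\gamma)^{n-1}$ is less than $1/2$.

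Let $e=\lfloor\mu M/(2m_1)\rfloor$ and $a=m_1e$, so that $e\Delta\sim aK$. By Lemma \ref{filt} and \eqref{flag}, the bundle $\pi^*(\cE_{r,M}(-e\Delta))$ has a filtration whose quotients are line bundles. They are indexed by the arrays $(l_{ij})$ of nonnegative integers with $\sum ip^il_{ij}\leq M$, and their classes are
$$\sum_{i,j}p^il_{ij}L_j-aK\ \sim\ aK+\sum_j b_jL_j,\qquad b_j=\sum_ip^il_{ij}-2a.$$
Let $M\to\infty$, keeping the model fixed. The points $y_{ij}=ip^il_{ij}/M$ become equidistributed in the simplex, and $\sum_j|b_j|/a=\gamma+o(1)$ uniformly. By Lemma \ref{morse}, for large $M$ the average of $\chi_1$ over the quotients is at least $a^nK^n/(3\,n!)>0$. By \eqref{chi}, the bundle has a nonzero section. This section descends to $X$ because $\pi_*\cO_Y=\cO_X$. We take $\tau=\mu/(3m_1)$.
\end{proof}

\begin{lemma}\label{curve}
Let $\cC$ be a smooth projective curve of genus $g$ over $W$, and let $\nu\colon\cC\to\cX$ be a morphism. If
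$$e\deg\nu^*\cO(\Delta)>M\max\{0,2g-2\},$$
then every global section of $\cE_{r,M}(-e\Delta)$ pulls back to zero on $J_r\cC$.
\end{lemma}

\begin{proof}
The pull-back is a section of $\cE^{\cC}_{r,M}\otimes\nu^*\cO(-e\Delta)$. By Lemma \ref{filt}, this bundle is filtered by line bundles of degrees $l(2g-2)-e\deg\nu^*\cO(\Delta)$ with $0\leq l\leq M$. All of these degrees are negative.
\end{proof}

\subsection{Local study of translations}

Let $\eta=(\eta_1,\ldots,\eta_n)$ be Witt vectors whose components $\eta_j^{(i)}$, for $0\leq i\leq r$, are formal variables. For a monomial $\eta^\alpha=\prod(\eta_j^{(i)})^{\alpha_{ij}}$ we put
$$\|\alpha\|=\sum_{i,j}p^i\alpha_{ij},$$
and we use the same notation for monomials $x^\alpha$ in the $x_j^{(i)}$. Working modulo powers of the ideal generated by the $\eta^{(i)}_j$, formula \eqref{taylor} translates a jet $z$ of $\cU$ to a jet $z+\eta$ with coordinates $x(z)+\eta$. For $P\in\cO(J_r\cU)$ we define $P_\alpha\in\cO(J_r\cU)$ by
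$$P(z+\eta)=\sum_\alpha P_\alpha(z)\eta^\alpha.$$

\begin{definition}
The \emph{order} of $P$ at $z\in J_r\cU(k)$ is $\ord_z(P)=\min\{\|\alpha\|:P_\alpha(z)\neq0\}$.
\end{definition}

The map $P\mapsto P(z+\eta)$ identifies the completed local ring at $z$ with $k[[\eta]]$. Thus $\ord_z$ is a valuation, nonnegative on regular functions. If $P$ comes from $J_{r-1}\cU$, its orders at $z$ and at the truncation of $z$ agree.

\begin{proposition}\label{transl}
If $P\in H^0(X,\cE_{r,M}(-e\Delta))$, then for every $\alpha$ we have
$$P_\alpha\in H^0\bigl(X,\cE_{r,M}(-e_\alpha\Delta)\bigr),\qquad e_\alpha=e-(2r+2)\|\alpha\|.$$
\end{proposition}

\begin{proof}
Let $\cV$ be a chart, let $S=\cO(J_r\cV)$, and let $\rho$ be the universal jet. By Lemma \ref{dagger}, $[\bar\delta]^{r+1}=\rho(\delta)w$ with $w\in W^\dagger(S)$. Over $S[1/\bar\delta]$ we substitute $\eta=[\bar\delta]^{2r+2}\zeta$, which means that
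$$\eta_j^{(i)}=\bar\delta^{(2r+2)p^i}\zeta_j^{(i)}.$$
Give the $\zeta_j^{(i)}$ weight zero, and let $S'$ be the quotient of $S[\zeta]$ by any power of the ideal that they generate. For $f\in\cO(\cV)$, formula \eqref{taylor} becomes
$$\rho_\eta(f)=\rho(f)+\sum_{\beta\neq0}\rho(\delta^{2|\beta|}f_\beta)\,w^{2|\beta|}\zeta^\beta.$$
By Lemmas \ref{dagger} and \ref{poles}, we have $\rho_\eta(f)\in W^\dagger(S')$ and $\rho_\eta(\delta)\in\rho(\delta)W^\dagger(S')$.

On $J_r\cV$, the function $P$ is $\bar\delta^{e}$ times a polynomial of weight at most $M$. By the two inclusions, its value at the jet $\rho_\eta$ is $\bar\delta^e$ times an element of $S'$ of weight at most $M$. The coefficient of $\zeta^\alpha$ in this value is $\bar\delta^{(2r+2)\|\alpha\|}P_\alpha$, and the result follows.
\end{proof}

\begin{definition}
For real $M\geq0$, let $B_r(M)\subseteq\cO(J_r\cU)$ be the span of the functions $fx^\alpha$, where $f\in H^0(X,\lfloor M\rfloor\Delta)$ and $x^\alpha$ is a monomial in the $x_j^{(i)}$, $1\leq i\leq r$, with $\|\alpha\|\leq M$.
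\end{definition}

Note that $B_r(M)B_r(M')\subseteq B_r(M+M')$ and $B_0(M)=H^0(X,\lfloor M\rfloor\Delta)$.

\begin{proposition}\label{size}
For $r\geq1$ we have $H^0(X,\cE_{r,M})\subseteq B_r(3r(r+1)M)$.
\end{proposition}

\begin{proof}
The monomials $x^\alpha$ of a section $P$ have weight at most $M$, so $\|\alpha\|\leq M$. To bound the poles of the coefficients, take a chart $\cV$ and let $S=\cO(V)[x_j^{(i)}:i\geq1]$. Then $S[1/\bar\delta]=\cO(J_r(\cV\cap\cU))$.

By smoothness, the reduction map lifts to $\sigma\colon\cO(\cV)\to W_{r+1}(\cO(V))$. Over $S[1/\bar\delta]$, the vectors $v_j=\rho(x_j)-\sigma(x_j)$ have zeroth component zero. Hence
$$\rho(f)=\sum_{|\beta|\leq r}\sigma(f_\beta)v^\beta\qquad\text{for }f\in\cO(\cV).$$
As $\sigma(\delta)$ divides $[\bar\delta]^{r+1}$ and $\delta x_j$ is regular, we have $[\bar\delta]^{r+1}v_j\in W_{r+1}(S)$. By Lemma \ref{poles}, we also have $[\bar\delta]^{2|\beta|(r+1)}\sigma(f_\beta)\in W_{r+1}(S)$. Therefore $[\bar\delta]^{3r(r+1)}\rho(f)\in W_{r+1}(S)$, that is, $\bar\delta^{3r(r+1)p^i}f^{(i)}\in S$ for all $i$. Applying this to \'etale coordinates of $\cV$ gives $\bar\delta^{3r(r+1)M}P\in S$.
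\end{proof}


\section{Relation between orders of vanishing and pluricanonical divisors}\label{s4}

The following zero estimate turns a function on a jet space into a divisor on $X$. It is essential that $\kappa$ does not depend on $X$, on $M$, or on $p$.

\begin{theorem}\label{zero}
Let $r\geq0$ and $\epsilon>0$. There are positive integers $\kappa$ and $p_0$, depending only on $n$, $r$ and $\epsilon$, such that the following holds for every model with $p>p_0$.

Let $M\geq1$, let $P\in B_r(M)$ be nonzero, and let $\Sigma\subseteq J_r\cU(k)$ be a set on which $\ord_z(P)\geq\epsilon M$. Then there is a nonzero $Q\in H^0(X,\kappa\Delta)$ which vanishes on the image of $\Sigma$ in $U$.
\end{theorem}

The proof alternates two operations. The first extracts an approximate $p$-th root.

\begin{lemma}\label{root}
Let $P\in B_r(M)$ be nonzero. There is a nonzero $Q\in B_r(M/p+n+2)$ such that
$$\ord_z(Q)\geq\frac1p\ord_z(P)-np^r\qquad\text{for all }z\in J_r\cU(k).$$
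\end{lemma}

\begin{proof}
We may assume that $M$ is an integer. The $x_j^{(i)}$ with $0\leq i\leq r$ are \'etale coordinates on $J_r\cU$. So we can write uniquely $P=\sum_\alpha x^\alpha Q_\alpha^p$, where $0\leq\alpha_{ij}<p$ and the $Q_\alpha$ are regular. We claim that any nonzero $Q_\alpha$ has the required properties.

For the membership in $B_r(M/p+n+2)$, it suffices to consider $f\in H^0(X,M\Delta)$ and to bound the poles of the $g_\beta$ in $f=\sum_\beta x^\beta g_\beta^p$, where $0\leq\beta_j<p$. The Cartier operator $\mathrm{Car}\colon F_*\Omega^n_X\to\Omega^n_X$ is $\cO_X$-linear (see \cite{BK05}, Section 1.3), and
$$g_\beta\,dx=\mathrm{Car}\Bigl(f\prod_jx_j^{p-1-\beta_j}\,dx\Bigr).$$
By \eqref{dx}, the form in parentheses has poles bounded by $(M+np+1)\Delta\leq p(\lfloor M/p\rfloor+n+1)\Delta$. Hence $g_\beta\,dx$ has poles bounded by $(\lfloor M/p\rfloor+n+1)\Delta$. Using \eqref{dx} again, $g_\beta\in H^0(X,(\lfloor M/p\rfloor+n+2)\Delta)$.

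For the order, write $P=\sum_\alpha\eta^\alpha R_\alpha^p$ in the completed local ring $k[[\eta]]$ at $z$, again with $0\leq\alpha_{ij}<p$. Different summands have no monomial in common, and $\|\alpha\|<np^{r+1}$. Therefore $p\ord_z(R_\alpha)\geq\ord_z(P)-np^{r+1}$ for all $\alpha$. The monomials $x^\alpha$ are also a basis of $k[[\eta]]$ over its subring of $p$-th powers. Expanding the $\eta^\alpha$ in this basis shows that each $Q_\alpha$ lies in the ideal generated by all the $R_{\alpha'}$, which proves the claim.
\end{proof}

The second operation removes the variables of the highest level, once their degree is small compared with $p$.

\begin{lemma}\label{elim}
Let $r,\ell\geq1$ be integers, let $N=\binom{\ell+n}{n}$, and suppose that $p>N$. Let $P\in B_r(\ell p^r)$ be nonzero. There is a nonzero $Q\in B_{r-1}(N(\ell+N)p^r)$ such that
$$\ord_z(Q)\geq\ord_z(P)-p^r\qquad\text{for all }z\in J_r\cU(k).$$
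\end{lemma}

\begin{proof}
Translating $x_j$ by $\Ver^{r-1}[t]$ changes only its last two components, according to the addition law of $W_2$. Differentiating at $t=0$ gives the commuting, translation-invariant derivations
$$D_j=\frac{\partial}{\partial x_j^{(r-1)}}-\bigl(x_j^{(r-1)}\bigr)^{p-1}\frac{\partial}{\partial x_j^{(r)}}.$$
By invariance, $D_j$ has the same expression in the variables $\eta$ at any point $z$. This expression is homogeneous of degree $-p^{r-1}$ for $\|\cdot\|$, so $D_j$ lowers $\ord_z$ by at most $p^{r-1}$. We also have $D_jB_r(M)\subseteq B_r(M+p^r)$. This is clear for $r\geq2$, and for $r=1$ it holds because $x_j$ and $\partial_j$ have poles bounded by $\Delta$. Finally,
\begin{equation}\label{pcurv}
D_j^p=\partial/\partial x_j^{(r)},
\end{equation}
since both sides are derivations and they agree on the coordinates, as $-(p-1)!=1$ in $k$.

Let $L$ be the function field of $J_{r-1}\cU$. The polynomials of degree at most $\ell$ in $x_1^{(r)},\ldots,x_n^{(r)}$ form an $L$-vector space of dimension $N$, which contains $P$ and is stable under the $D_j$. Let $I_s$ be the subspace spanned by the $D^\beta P$ with $|\beta|\leq s$. By the Leibniz rule, $I_s=I_{s+1}$ implies that $I_s$ is stable under the $D_j$. Hence $I=I_{N-1}$ is stable under the $D_j$, and by \eqref{pcurv} under the $\partial/\partial x_j^{(r)}$. As $I\neq0$ and $\ell<p$, we conclude that $1\in I$.

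Choose a basis $P_1,\ldots,P_t$ of $I$ among the $D^\beta P$ with $|\beta|<N$. Their coefficients form a $t\times N$ matrix of rank $t$ with entries in $B_{r-1}((\ell+N)p^r)$. Let $Q$ be a nonzero $t\times t$ minor. It lies in $B_{r-1}(N(\ell+N)p^r)$. By Cramer's rule, the expression of $1$ in this basis gives $Q=\sum_ic_iP_i$ with $c_i\in\cO(J_{r-1}\cU)$. Therefore
$$\ord_z(Q)\geq\min_i\ord_z(P_i)\geq\ord_z(P)-Np^{r-1}\geq\ord_z(P)-p^r.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{zero}]
Put $\ell_0=\lceil4n/\epsilon\rceil$ and $\ell=\ell_0+2n+5$. Choose $s\geq0$ with $p^{r+s}\geq M$, and let $q=\lceil\ell_0p^{r+s}/M\rceil$. Then $P^q$ lies in $B_r((\ell_0+1)p^{r+s})$ and has order at least $4np^{r+s}$ on $\Sigma$. Apply Lemma \ref{root} $s$ times. Since $\sum_{i\geq0}p^{-i}\leq2$, we obtain a nonzero
$$P'\in B_r((\ell_0+1)p^r+2n+4)\subseteq B_r(\ell p^r)$$
whose order on $\Sigma$ is at least $2np^r$.

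We now argue by induction on $r$. If $r=0$, take $\kappa=\ell$ and $Q=P'$. If $r\geq1$, assume that $p>N=\binom{\ell+n}{n}$. Lemma \ref{elim} gives a nonzero element of $B_{r-1}(N(\ell+N)p^r)$ with order at least $p^r$ on the image of $\Sigma$ in $J_{r-1}\cU(k)$. We apply the induction hypothesis to it with $\epsilon'=1/(N(\ell+N))$, which depends only on $n$ and $\epsilon$.
\end{proof}


\section{Proof of Theorem \ref{main} and the estimates for surfaces}\label{s5}

We return to varieties over $\mathbb{C}$, and write $X_k$ for the special fibre of a model.

\begin{proof}[Proof of Theorem \ref{main}]
Let $r$ and $\tau$ be given by Proposition \ref{exist}, and put
$$A=\lceil2/\tau\rceil,\qquad\epsilon=\frac{\tau}{12r(r+1)^2}.$$
Let $\kappa$ and $p_0$ be given by Theorem \ref{zero}, and put $m=(\kappa+1)m_1$. All these numbers depend only on $n$.

Choose $\Delta$ as in Section \ref{coord}. Call a curve $C\not\subseteq\Delta$ \emph{exceptional} if \eqref{ineq} fails for it. Such a curve has $K\cdot C>0$, and therefore
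\begin{equation}\label{exc}
K\cdot C>A\max\{0,2g(C)-2\}.
\end{equation}
It is enough to find a nonzero section of $\cO(\kappa\Delta)$ vanishing on all exceptional curves, since adding $\Delta$ to its divisor gives $Z$. As $H^0(X,\kappa\Delta)$ is finite-dimensional, it suffices to do this for an arbitrary finite set $C_1,\ldots,C_t$ of exceptional curves.

Let $\nu_i\colon\tilde C_i\to X$ be their normalizations, and suppose for a contradiction that
\begin{equation}\label{res}
H^0(X,\kappa\Delta)\to\bigoplus_{i=1}^tH^0(\tilde C_i,\nu_i^*\cO(\kappa\Delta))
\end{equation}
is injective. Localizing the ring $R$ of Section \ref{coord} further, we can assume that on every fibre the map \eqref{res} is injective and no $\tilde C_i$ is mapped into $\Delta$. Choose a model $\nu_i\colon\cC_i\to\cX$ with $p>p_0$.

By Proposition \ref{exist}, there is a nonzero $P\in H^0(X_k,\cE_{r,M}(-e\Delta))$ with $e\geq\tau M$. Suppose that $\|\alpha\|\leq\tau M/(4r+4)$. By Proposition \ref{transl}, $P_\alpha$ is a global section of $\cE_{r,M}(-e_\alpha\Delta)$ with $e_\alpha\geq\tau M/2\geq M/A$. By \eqref{exc} and Lemma \ref{curve}, it pulls back to zero on each $J_r\cC_i$.

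Let $\Sigma$ be the set of points of $J_r\cU(k)$ coming from the $J_r\cC_i(k)$, and put $M'=3r(r+1)M$. We have shown that
$$\ord_z(P)\geq\frac{\tau M}{4r+4}=\epsilon M'\qquad\text{for all }z\in\Sigma.$$
By Proposition \ref{size}, $P\in B_r(M')$. Theorem \ref{zero} now gives a nonzero $Q\in H^0(X_k,\kappa\Delta)$ vanishing on the image of $\Sigma$. Since $\cC_i$ is smooth, each of its $k$-points lifts to $J_r\cC_i(k)$. Hence $\nu_i^*Q$ vanishes on a dense open set, for every $i$. This contradicts the injectivity of \eqref{res} on the special fibre.

Finally, \eqref{ineq} fails for rational curves, and for elliptic curves with $K\cdot C>0$. The curves with $K\cdot C=0$ lie in $\Delta$. So $Z$ contains all rational and elliptic curves.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surf}]
Since $K$ is nef, the canonical degrees of the components of $Z$ add up to at most $K\cdot Z=mK^2$. This gives the first and the last inequality, and shows that at most $mK^2$ components have positive canonical degree.

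The curves with $K\cdot C=0$ are the $(-2)$-curves. Their classes are linearly independent, so there are at most $b_2(X)=c_2-2+4q$ of them, where $q$ is the irregularity. We have $q\leq p_g\leq K^2/2+2$ (see \cite{BHPV04}, Chapter VII). Together with \eqref{noether}, this gives $b_2(X)\leq7K^2+42\leq49K^2$.

For optimality, let $X_0$ be the symmetric square of a hyperelliptic curve of genus $4$. It is a minimal surface of general type with $q=4$, and the hyperelliptic pencil gives a smooth rational curve $\Gamma\subseteq X_0$ with $K_{X_0}\cdot\Gamma=1$. For every $t\geq1$ there is a connected \'etale cover of $X_0$ of degree $t$. It is minimal, it has $K^2=tK_{X_0}^2$, and it contains $t$ copies of $\Gamma$, each of canonical degree one.
\end{proof}


\section{Curves of low genus on smooth surfaces in $\mathbb{P}^3$}\label{s6}

For a smooth surface in $\mathbb{P}^3$, pluricanonical divisors are complete intersections, and the exceptional set is cut out by a single equation.

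\begin{proof}[Proof of Corollary \ref{P3}]
We have $\cO(K_X)=\cO_X(d-4)$, and $X$ is projectively normal. Hence the divisor $Z$ of Theorem \ref{main} is cut out by a surface of degree $m(d-4)$, and $\deg Z=md(d-4)$.

Let $C\not\subseteq Z$ be a curve of degree $e$ and geometric genus $g$. Projecting to a plane gives $2g-2\leq e(e-3)<e^2$. By \eqref{ineq},
$$(d-4)e\leq A(2g-2)<Ae^2.$$
Therefore $e>(d-4)/A$, and then $2g-2\geq(d-4)e/A>(d-4)^2/A^2$.
\end{proof}

The Fermat surface of degree $d$ contains $3d^2$ lines, so the bound on the total degree has the right order. The same is true of the bound on the genus, since every smooth surface of degree $d$ has infinitely many plane sections of genus $(d-1)(d-2)/2$.


\end{document}
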